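\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amssymb,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}\newcommand{\cL}{\mathcal L}\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}\newcommand{\p}{\partial}\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\osc}{osc}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\title[Global well-posedness and quasi-invariance for 1D NLS]{Global well-posedness and quasi-invariance of Gaussian measures for the 1D generalized nonlinear Schr\"odinger equation, with the full subcritical range in the quintic case}
\author{Claude}
\date{Autonomous unpublished manuscript}

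\begin{document}

\begin{abstract}
We study the defocusing Schr\"odinger equation on the circle with an odd power $p\ge5$. Knezevitch proved that Gaussian data of law $\mu_s$ give global solutions almost surely for $s_p<s\le\frac32$, where $s_p>\frac54$ and $s_p\to\frac32$ as $p\to\infty$. We lower this threshold to $\frac12$ for $p=5$, to $1$ for $p=7,9$, and below $\frac76$ for every $p$, and we prove that $\mu_s$ is quasi-invariant in these ranges. Global existence holds for every datum of the corresponding Sobolev regularity. In particular, the quintic equation is globally well-posed in $H^\sigma(\T)$ for all $\sigma>0$, with no restriction on the mass. The main tools are an inverse Strichartz inequality on short time intervals and an interaction estimate between high-frequency mass and low-frequency energy.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the equation
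\begin{equation}\label{NLS}
i\p_tu+\p_x^2u=|u|^{p-1}u,\qquad u|_{t=0}=u_0\in H^\sigma(\T),\tag{pNLS}
\end{equation}
on $\T=\R/2\pi\Z$, where $p\ge5$ is odd and $\|u\|_{H^\sigma}^2=\sum_k\jb k^{2\sigma}|\hat u(k)|^2$. Smooth solutions are global, because they conserve the mass $\|u\|_{L^2}^2$ and the Hamiltonian
\[
H(u)=\frac12\int_\T|\p_xu|^2+\frac1{p+1}\int_\T|u|^{p+1}.
\]
We work with $\sigma<1$, where $H$ may be infinite. We first describe what is known.

\medskip\noindent\textbf{Local well-posedness:} Bourgain \cite{B93} constructed local solutions for $\sigma>\frac12-\frac2{p-1}$, the whole range above scaling. For the quintic equation this is $\sigma>0$.

\medskip\noindent\textbf{Deterministic globalization:} For $p=5$, the $I$-method \cite{CKSTT} and normal forms gave global solutions slightly below $H^{1/2}$ \cite{B04}, then for $\sigma>\frac25$ \cite{LWX}, and recently for $\sigma>\frac13$ in work of Dodson \cite{D26}. Skouloudis and Yu \cite{SY} reached $\sigma>0$ for data of small mass. Both \cite{D26} and \cite{SY} leave open the case of large mass and arbitrary $\sigma>0$. Its analogue for the cubic equation on $\T^2$ was solved by Herr and Kwak \cite{HK}. For $p\ge7$, it is noted in \cite{K25} that the $I$-method should give some threshold below $1$. We know of no explicit one on $\T$.

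\medskip\noindent\textbf{Probabilistic globalization:} Let $\mu_s$ be the law of
\[
u_0^\omega=\sum_{k\in\Z}\frac{g_k(\omega)}{\jb k^s}e^{ikx},
\]
where the $g_k$ are independent standard complex Gaussians, $\E|g_k|^2=1$. This series lies in $H^\sigma$ almost surely if and only if $\sigma<s-\frac12$. For $s=1$, almost sure global existence follows from the invariance of the Gibbs measure \cite{B94}. Replacing invariance by quantitative quasi-invariance, as Forlano and Tolomeo did in \cite{FT}, Knezevitch \cite[Theorem 1.1]{K25} proved almost sure global existence for
\[
s_p<s\le\frac32,\qquad s_p=\frac32-\frac{p-\sqrt{p^2-8}}4 .
\]
That proof uses a renormalized energy, which is defined only for $s>\frac54$. Our first result goes below $\frac54$ for every $p$, and it has no exceptional set. Put
\[
\sigma_5=0,\qquad\sigma_7=\frac12,\qquad\sigma_p=\frac{2(p-3)}{3(p-1)}\quad(p\ge9).
\]

\begin{thm}\label{T1}
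Let $p\ge5$ be odd and $\sigma_p<\sigma<1$. Then \eqref{NLS} is globally well-posed in $H^\sigma(\T)$. There is $\alpha=\alpha(p,\sigma)$ such that its flow $\Phi_t$ satisfies
\begin{equation}\label{growth}
\|\Phi_tu_0\|_{H^\sigma}\le C_R(1+|t|)^\alpha\qquad\text{whenever }\|u_0\|_{H^\sigma}\le R.
\end{equation}
In particular, $\mu_s$-almost every datum gives a global solution if $s>\sigma_p+\frac12$.
\end{thm}

The two thresholds in $s$ compare as follows.
\[
\begin{array}{c|ccccc}
p&5&7&9&11&\to\infty\\\hline
s_p\ \text{(rounded)}&1.281&1.351&1.386&1.408&3/2\\
\sigma_p+\frac12&1/2&1&1&31/30&7/6
\end{array}
\]

\medskip\noindent\textbf{Transport of the Gaussian measures:} The quasi-invariance problem for Hamiltonian PDEs goes back to Tzvetkov \cite{Tz}. For \eqref{NLS}, quasi-invariance is known for $s_p<s\le\frac32$ \cite{K25}, and for $s>\frac9{10}$ when $p=5$ \cite{K24,K25a}. We obtain it throughout the range of Theorem \ref{T1}.

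\begin{thm}\label{T2}
Let $\sigma_p+\frac12<s\le\frac32$, and let $\sigma<s-\frac12$ be close to $s-\frac12$. For every $t\in\R$, the measures $(\Phi_t)_\#\mu_s$ and $\mu_s$ are equivalent. If moreover $s>1$, there is $\alpha'$ such that the density $g_{s,t}$ satisfies
\[
|\log g_{s,t}|\le C_R(1+|t|)^{\alpha'}\qquad\mu_s\text{-almost everywhere on }\{\|u\|_{H^\sigma}\le R\}.
\]
\end{thm}

\noindent\textbf{Further remarks:}

\noindent-- For $p=5$ we cover every $\mu_s$ below the energy level that is carried by $L^2(\T)$. For $p\ge7$ we do not reach the threshold of the local theory, and for $p\ge11$ the interval $1<s\le\sigma_p+\frac12$ remains open. Our density bound is an $L^\infty$ bound on balls. It does not contain the $L^q$ bounds of \cite{K25}, which are localized by the renormalized energy.

\noindent-- For $p=5$ we follow the strategy of \cite{HK}: an inverse Strichartz inequality transfers Dodson's scattering theorem \cite{D16} to the torus. The transfer uses induction on the mass, in the spirit of \cite{B99}, and an extinction estimate as in \cite{IP}. The inverse inequality, Theorem \ref{inv}, is the main new ingredient. We derive it from refined decoupling \cite{GIOW}. It implies a lossless Strichartz estimate, which was first proved, on longer intervals, in \cite{SY}. That such an estimate can be combined with the $I$-method to reach $\sigma>0$ is also shown there. We do not use the results of \cite{SY}.

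\noindent-- For $p\ge7$ we use a bilinear virial argument in the manner of \cite{PV,D26}, with the full nonlinear energy density as one of the two densities. Our division of symbols is inspired by \cite{IT}. The formula $\frac{2(p-3)}{3(p-1)}$ gives Dodson's exponent $\frac13$ at $p=5$.

\noindent-- Sections \ref{Sglob} and \ref{Sqi} deduce the theorems from three propositions, which are proved in Sections \ref{Snf}--\ref{Sprob}.

\section{Preliminaries}

We write $F(u)=|u|^{p-1}u$, $S(t)=e^{it\p_x^2}$ and $\cL=i\p_t+\p_x^2$. The norm $\|\cdot\|_{L^q}$ is taken in $x$, while $\|\cdot\|_q$ is a space-time norm over the time interval under discussion. The oscillation of a function of time over $J$ is $\osc_J$. The letters $d,D,K,L,N,Q$ denote powers of $2$.

Let $\pi_I$ be the sharp Fourier projector onto $I$, and $\pi_N=\pi_{[-N,N]}$. Fix a real even $\varphi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. Let $P_{\le\ell}$ have symbol $\varphi(k/\ell)$, and put $P_{>\ell}=1-P_{\le\ell}$, $P_L=P_{\le L}-P_{\le L/2}$ and $P_1=P_{\le1}$. The symbol $\tau$ in front of a function denotes an arbitrary spatial translation, which may change at each occurrence. An \emph{average of translates} of $g$ is the convolution of $g$ with a measure of total variation $O(1)$. Smooth multipliers at a single scale produce such averages.

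\subsection{Linear estimates}
For an interval $I$, Bourgain's estimate \cite{B93} is
\begin{equation}\label{L6}
\|S(t)\pi_If\|_{L^6([0,1]\times\T)}\lesssim_\eps|I|^\eps\|f\|_{L^2}.
\end{equation}
Majorizing $1_J$ by a function with Fourier support in $[-1/|J|,1/|J|]$ gives
\begin{equation}\label{mv}
\int_J\Big|\sum_kc_ke^{i\lambda_kt}\Big|^2dt\lesssim|J|\sum_B\Big(\sum_{\lambda_k\in B}|c_k|\Big)^2,
\end{equation}
where $B$ runs over a partition of $\R$ into intervals of length $1/|J|$. For $d$-separated $\lambda_k$ the right side is $\lesssim(|J|+d^{-1})\sum|c_k|^2$. We apply this to each Fourier coefficient of a product. If the frequencies of $f_1,f_2$ lie in two intervals at distance $\gtrsim d$, we get
\begin{equation}\label{bil}
\|S(t)f_1\,S(t)f_2\|_{L^2(J\times\T)}^2\lesssim(|J|+d^{-1})\|f_1\|_{L^2}^2\|f_2\|_{L^2}^2.
\end{equation}
We also need van der Corput's second derivative test and Weyl's inequality in the form of \cite[Lemma 3.18]{B93}:
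\begin{align}
\Big|\sum_{k\in I}e^{i(kx-k^2t)}\Big|&\lesssim|t|^{-1/2}+|I||t|^{1/2},\label{vdc}\\
\Big|\sum_k\varphi(k/d)e^{i(kx-k^2t)}\Big|&\lesssim\frac d{\sqrt q\,(1+d|\frac t{2\pi}-\frac aq|^{1/2})}.\label{weyl}
\end{align}
In \eqref{weyl}, $1\le q\le d$, $(a,q)=1$ and $|\frac t{2\pi}-\frac aq|\le\frac1{qd}$.

\subsection{Two quoted theorems}
Cover the $R^{-1}$-neighbourhood of a bounded arc of the parabola by $R^{-1/2}\times R^{-1}$ blocks. To each block associate a finitely overlapping family of $R^{1/2+\beta}\times R$ tubes normal to it. A \emph{wave packet} $g_{\mathcal T}$ is supported in the double of such a tube $\mathcal T$ and has Fourier support in the double of its block, up to rapidly decaying errors.

\begin{thm}[{Refined decoupling, \cite[Theorem 4.2]{GIOW}; see \cite[Theorem 1.1(a)]{DORZ} for this form}]\label{RD}
Let $0<\beta\ll\eps$ and let $g=\sum_{\mathcal T\in\mathbb W}g_{\mathcal T}$ be a sum of wave packets. Let $Y$ be a union of $R^{1/2}$-squares in a ball of radius $R$, each meeting at most $M$ tubes of $\mathbb W$. Then
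\[
\|g\|_{L^6(Y)}^6\lesssim_\eps R^\eps M^2\sum_{\mathcal T\in\mathbb W}\|g_{\mathcal T}\|_{L^6(\R^2)}^6.
\]
\end{thm}

\begin{thm}[Dodson \cite{D16}]\label{dod}
Let $p=5$, $a\in[-\infty,\infty]$ and $\|\phi\|_{L^2(\R)}^2\le M$. The equation $U=S(t)\phi-i\int_a^tS(t-t')F(U)\,dt'$ has a global solution on $\R\times\R$, and $\|U\|_{L^6(\R^2)}\le C(M)$.
\end{thm}

For $a=\pm\infty$ this includes the standard construction of the wave operators.

\subsection{Local theory}
Let $\Phi^N_t$ be the global flow of the truncated equation $\cL u=\pi_NF(\pi_Nu)$. Let $X^{r,b}$ be the space with norm $\|S(-t)u\|_{H^b_tH^r_x}$, and $X^{r,b}(J)$ its restriction to $J$. Interpolating \eqref{L6} with the Sobolev embedding, for each $\eps>0$ we find $b'<\frac12$ such that
\begin{equation}\label{L6X}
\|P_{\le L}u\|_6\lesssim L^\eps\|u\|_{X^{0,b'}}.
\end{equation}

We use the following standard facts \cite{B93,B94}, for $\sigma>\frac12$, or $p=5$ and $\sigma>0$. Data of $H^\sigma$ norm at most $R$ have solutions for a time $\gtrsim(1+R)^{-C}$, which depend continuously on the data. On any compact interval of existence, $\Phi^N_tu_0\to\Phi_tu_0$ uniformly in $H^\sigma$. If $p=5$, $|J|\le1$ and $\sup_J\|u\|_{H^\sigma}\le R$, then for some $b>\frac12$,
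\begin{equation}\label{crude}
\|u\|_{X^{\sigma,b}(J)}\lesssim(1+R)^C,\qquad\text{hence}\qquad\|P_Lu\|_6\lesssim_\eps L^{\eps-\sigma}(1+R)^C.
\end{equation}
The $X^{r,b}$ norms depend only on the modulus of the Fourier transform. So \eqref{crude} holds uniformly for the truncated equations, and also when a bounded symbol is inserted in the nonlinearity.

\subsection{The resonant function and the symmetrized symbols}
Give the \emph{slots} $j=1,\dots,p+1$ the signs $\iota_j=(-1)^{j-1}$. On the hyperplane $\Gamma=\{\sum\iota_jk_j=0\}$ put
\[
\Omega=\sum_j\iota_jk_j^2,\qquad\psi_a=\sum_j\iota_ja(k_j),\qquad
\Lambda(b;u_1,\dots,u_{p+1})=\sum_{\vec k\in\Gamma\cap\Z^{p+1}}b(\vec k)\prod_j\hat u_j(k_j)^{\iota_j}.
\]
Here the exponent $-1$ means complex conjugation. We write $\Lambda(b)$ when all entries equal $u$. Let $u$ be a smooth solution of \eqref{NLS}, or let $u=\pi_N\Phi^N_tu_0$. For real $a$, differentiation and symmetrization give
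\begin{align}
\frac d{dt}\sum_ka(k)|\hat u(k)|^2&=\frac{2i}{p+1}\Lambda(\psi_a),\label{flux}\\
i\Lambda(b\Omega)&=-\frac d{dt}\Lambda(b)-i\sum_j\iota_j\Lambda(b;u,\dots,\cL u,\dots,u),\label{nf}
\end{align}
with $\cL u$ in slot $j$.

\subsection{Probabilistic tools}
Two slots are \emph{matched} if they have opposite signs and equal frequencies. A \emph{pairing} $\mathcal P$ of a set $Z$ of slots is a collection of disjoint pairs of slots of opposite signs. We write $\vec k\in\mathcal P$ if these pairs are matched and no two unpaired slots of $Z$ are matched. The \emph{free variables} are the unpaired frequencies and one frequency for each pair. The following bound is standard; compare \cite{DNY}.

\begin{lem}\label{pair}
For $s>\frac12$ and finitely supported $c$ on $\Z^Z$,
\[
\E\Big|\sum_{\vec k}c(\vec k)\prod_{j\in Z}\frac{g_{k_j}^{\iota_j}}{\jb{k_j}^s}\Big|^2\lesssim\sum_{\mathcal P}\sum_{\vec k\in\mathcal P}|c(\vec k)|^2\prod_{k\ \mathrm{free}}\jb k^{-2s}.
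\]
\end{lem}

\begin{proof}
Assign to each $\vec k$ one $\mathcal P$ with $\vec k\in\mathcal P$, and treat each $\mathcal P$ separately. By rotation invariance of each $g_k$, two monomials are orthogonal unless their unpaired frequencies agree up to a permutation. For the sum over the paired frequencies, use the triangle inequality and then Cauchy--Schwarz for the finite measure $\prod\jb k^{-2s}$.
\end{proof}

We also use the Wiener chaos estimate: all moments of a Hilbert-valued Gaussian polynomial of bounded degree are controlled by its second moment.

\section{Almost conservation and globalization of the local solutions}\label{Sglob}

We use the following variant of the modified energy of the $I$-method:
\[
\cE_N(u)=\|u\|_{L^2}^2+N^{2\sigma-2}H(P_{\le N}u)+\sum_{K>N}K^{2\sigma}\|P_Ku\|_{L^2}^2.
\]
If $\cE_N(u)\le R$, then with constants depending on $R$,
\begin{equation}\label{apriori}
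\|P_{\le N}u\|_{H^1}\lesssim N^{1-\sigma},\quad\|P_Lu\|_{L^2}\lesssim\lambda_L:=\max(N^{1-\sigma}L^{-1},L^{-\sigma}),\quad\|u\|_{H^\sigma}\lesssim N.
\end{equation}
The next proposition is proved in Section \ref{Snf} for $p\ge7$ and in Section \ref{Squintic} for $p=5$.

\begin{prop}\label{AC}
Let $\sigma_p<\sigma<1$. There is $\delta=\delta(p,\sigma)>0$ with the following property. Let $R>0$ and $N\ge N_0(R,p,\sigma)$. If a smooth solution satisfies $\cE_N(u)\le R$ on an interval $J$ with $|J|\le1$, then $\osc_J\cE_N(u)\lesssim_RN^{-\delta}$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $u_0$ be smooth with $\|u_0\|_{H^\sigma}\le R_0$. There is $R=R(R_0)$ such that $\cE_N(u_0)\le R/2$ for all $N$. To bound the potential energy, use $\|w\|_{L^6}^6\lesssim\|w\|_{L^2}^4\|w\|_{H^1}^2$ if $p=5$, and $H^\sigma\subset L^\infty$ if $p\ge7$. For large $N$, Proposition \ref{AC} and continuity give $\cE_N(u(t))\le R$ for $|t|\le N^{\delta/2}$. By \eqref{apriori}, this is \eqref{growth} with $\alpha=2/\delta$. Approximation by smooth data and the local theory extend the bound to all of $H^\sigma$, and the bound excludes blow-up.
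\end{proof}

\section{Quasi-invariance for the original flow}\label{Sqi}

Fix $t$, let $J$ be the interval between $0$ and $t$, and put
\[
\ell_N(u_0)=\big|\|\pi_N\Phi^N_tu_0\|_{H^s}^2-\|\pi_Nu_0\|_{H^s}^2\big|.
\]
We assume two propositions, proved in Sections \ref{Snf} and \ref{Sprob}.

\begin{prop}\label{Qdet}
If $\frac12<\sigma<1$ and $s<2\sigma$, then uniformly in $N$,
\[
\ell_N(u_0)\lesssim(1+|t|)\Big(1+\sup_{t'\in J}\|\Phi^N_{t'}u_0\|_{H^\sigma}\Big)^C.
\]
\end{prop}

\begin{prop}\label{Qprob}
If $p=5$ and $\frac12<s\le1$, then $\sup_N\mu_s(\ell_N>\lambda)\to0$ as $\lambda\to\infty$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{T2}]
The map $\Phi^N_t$ preserves Lebesgue measure on the modes $|k|\le N$ and rotates the other modes. Hence $\mu_s(\ell_N\le\lambda,\ \Phi^N_tu_0\in O)\le e^\lambda\mu_s(O)$. Since $\Phi^N_t\to\Phi_t$ pointwise, Fatou's lemma gives, for every Borel set $\Sigma$ and open set $O$,
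\begin{equation}\label{cv}
\mu_s(\Sigma\cap\Phi_t^{-1}O)\le e^\lambda\mu_s(O)+\limsup_N\mu_s(\Sigma\cap\{\ell_N>\lambda\}).
\end{equation}
By outer regularity, \eqref{cv} holds for all Borel sets $O$. Take $\Sigma=H^\sigma$. By one of the two propositions, the last term tends to $0$ as $\lambda\to\infty$. Thus $(\Phi_t)_\#\mu_s\ll\mu_s$, and the same statement for $-t$ gives equivalence.

Now let $s>1$, so that $s<2\sigma$ for $\sigma$ close to $s-\frac12$. Let $B$ be the ball of radius $R$ in $H^\sigma$. By Proposition \ref{Qdet} and \eqref{growth}, we have $\limsup\ell_N<\lambda:=C_R(1+|t|)^{\alpha'}$ on $\Sigma=B\cup\Phi_{-t}B$. For this choice the last term of \eqref{cv} vanishes, and the same is true with $-t$ in place of $t$. For $O\subset B$ we obtain $\mu_s(\Phi_{-t}O)\le e^\lambda\mu_s(O)$ and $\mu_s(O)\le e^\lambda\mu_s(\Phi_{-t}O)$. Hence $|\log g_{s,t}|\le\lambda$ almost everywhere on $B$.
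\end{proof}

\section{Normal form reduction and the higher powers}\label{Snf}

In this section $\frac12<\sigma<1$ and $|J|\le1$.

\subsection{Division by the resonant function}
Fix a real point $\xi^0\in\Gamma\setminus\{0\}$. Call slot $j$ \emph{high} if $\xi^0_j\ne0$ and \emph{low} otherwise. Let $\nu\ge2$ be the number of high slots. Two high slots are \emph{separated} if their coordinates in $\xi^0$ differ. The following monomials are called \emph{admissible}:
\begin{itemize}
\item $\xi_j\xi_l$, with $j\ne l$ both low;
\item $\xi_j$ with $j$ low, if $\nu\ge4$;
\item $1$, if $\nu\ge5$, or if $\nu=4$ and the high slots form two separated pairs.
\end{itemize}

\begin{lem}\label{div}
Let $\alpha$ be smooth and $\Psi=\sum_{j\ \mathrm{high}}\iota_j\alpha(\xi_j)$. On a neighbourhood of $\xi^0$ in $\Gamma$, independent of $\alpha$, the function $\Psi$ and the squares $\xi_j^2$ of the low variables are combinations of $\Omega$ and admissible monomials with smooth coefficients. The coefficients are controlled by the derivatives of $\alpha$ near the nonzero $\xi_j^0$.
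\end{lem}

\begin{proof}
We may assume that $\Omega(\xi^0)=0$ and that $1$ is not admissible. Then $\nu\ne3$. Indeed, if three nonzero numbers satisfy $\eta_1+\eta_2+\eta_3=0$, then neither $\eta_1^2+\eta_2^2+\eta_3^2$ nor $\eta_1^2+\eta_2^2-\eta_3^2=-2\eta_1\eta_2$ vanishes.

If $\nu=2$, the high slots have opposite signs and equal coordinates. Label them $1,2$ and put $x=\xi_1-\xi_2=-\sum_{\rm low}\iota_j\xi_j$. Modulo admissible monomials, $\iota_j\xi_j^2\equiv-x\xi_j$ for low $j$. Therefore
\[
\Omega\equiv x\Big(\xi_1+\xi_2-\sum_{\rm low}\xi_j\Big).
\]
The second factor does not vanish near $\xi^0$, so $x$ has the required form. Hence so do $\xi_j^2$ and $\Psi=\alpha(\xi_1)-\alpha(\xi_2)$.

If $\nu=4$, three of the high coordinates have a common value $\eta$. Let $e\in\{\pm1,\pm3\}$ be the sum of their signs, and let $\eta'$ be the fourth coordinate, with sign $\iota$. The relations $e\eta+\iota\eta'=e\eta^2+\iota\eta'^2=0$ give $e=-\iota$ and $\eta'=\eta$. So we may label the high slots $1,2,3,4$. Use $\xi_2$, $x=\xi_1-\xi_2$, $y=\xi_3-\xi_2$ and the low variables as coordinates on $\Gamma$. When the low variables vanish, $\Omega=-2xy$ and $\Psi=b\Omega$, where
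\[
b=\frac12\int_0^1\!\!\int_0^1\alpha''(\xi_2+rx+r'y)\,dr\,dr'.
\]
Thus $\Psi-b\Omega$ is a combination of the low variables, which are admissible. The same is true of their squares.
\end{proof}

In the next lemma $h,h',h''$ denote translates of $\chi(-i\p_x/L)u$, where $\chi$ ranges over a fixed finite subset of $C_c^\infty(\R\setminus\{0\})$. A \emph{block} is one of the products
\begin{equation}\label{blocks}
h\cdot\tau\p_xP_{\le c'L}u,\qquad L\,hh'\ \text{ with frequency intervals at distance}\gtrsim L,\qquad L\,hh'h''.
\end{equation}
In the first product, $c'$ may be taken as small as we wish relative to the distance from $0$ to the support of $\chi$. Let $\mathcal B_L$ be the supremum of the $L^2(J\times\T)$ norms of the blocks. Let $\mathcal R_L$ be the supremum of
\[
\sup_J\int_\T|hh'||\tau u|^{p-1}+\int_J\!\int_\T\Big(|\cL h||h'||\tau u|^{p-1}+|hh'||\tau\cL u||\tau u|^{p-2}\Big).
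\]

\begin{lem}\label{NF}
Let $a$ be real, supported in $K/2\le|k|\le2K$, with $|a^{(j)}|\lesssim_jK^{2-j}$. For $u$ as in \eqref{flux},
\[
\osc_J\sum_ka(k)|\hat u(k)|^2\lesssim\sum_{L\gtrsim K}\Big(\mathcal B_L^2(1+\|u\|_\infty)^{p-3}+\mathcal R_L\Big).
\]
\end{lem}

\begin{proof}
Split $\psi_a$ smoothly into the regions $|\vec k|\sim L$, $L\gtrsim K$. Then use a fixed finite partition of unity in $\xi=\vec k/L$, subordinate to small neighbourhoods given by Lemma \ref{div}. On each patch,
\[
\psi_a=L^2\sum_{\rm high}\iota_j\alpha(\xi_j)+L^2\sum_{\rm low}\iota_j\xi_j^2\,\frac{a(k_j)}{k_j^2},\qquad\alpha(\xi)=L^{-2}a(L\xi).
\]
The function $\alpha$ is uniformly smooth away from $0$. The multiplier $a(k)/k^2$ acts on a single factor, as an average of translates. By Lemma \ref{div}, it remains to treat symbols $b\Omega(\vec k)$ and $L^2bg(\xi)$, where $g$ is admissible and $b$ is a smooth function of $\xi$ supported in the patch. Extend $b$ to $\R^{p+1}$ and apply Fourier inversion. The forms become averages of integrals of products of translates, with each factor localized near frequency $L\xi_j^0$.

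For $b\Omega$, the identity \eqref{nf} and H\"older's inequality give $\mathcal R_L$. For $L^2bg$, the product contains two disjoint blocks. If $g=\xi_j\xi_l$, both are of the first type. If $g=\xi_j$, one is of the first type and one of the third. If $g=1$, we use two separated pairs when $\nu=4$, a separated pair and a triple when $\nu=5$, and two triples when $\nu\ge6$. A separated pair exists when $\nu=5$, because a signed sum of five equal nonzero numbers cannot vanish. At most $p-3$ factors remain, and we put them in $L^\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Qdet}]
Let $u=\pi_N\Phi^N_tu_0$ satisfy $\|u\|_{H^\sigma}\le R$ on an interval of length at most $1$, with $R\ge1$. Then $\|\cL u\|_{H^\sigma}\lesssim R^p$. Duhamel's formula, \eqref{bil} and \eqref{L6} give $\mathcal B_L\lesssim R^CL^{1-2\sigma}$. Putting the two high factors in $L^2$ gives $\mathcal R_L\lesssim R^CL^{-2\sigma}$. So the bound in Lemma \ref{NF} is $R^CK^{2-4\sigma}$. Apply it to $K^{2-2s}$ times the dyadic pieces of $\jb k^{2s}$, the lowest piece being controlled by the mass. The resulting series $\sum_KK^{2s-4\sigma}$ converges.
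\end{proof}

\subsection{An interaction estimate}
Let $p\ge7$ and let $u$ be as in Proposition \ref{AC}. Put $\Theta=N^{4(1-\sigma)/(p+3)}$. We have $\sigma>\frac{2(p-3)}{3(p-1)}$, which gives
\begin{equation}\label{thr}
\Theta^{\frac{p-3}2}=N^{\sigma-\delta_0}\ \text{ with }\delta_0>0,\qquad\Theta^{\frac{p-1}2}\le N^{2/3}.
\end{equation}
Below, $L\gtrsim N$ means $L\ge c_1N$ for any fixed $c_1>0$, on which constants may depend. For such $L$, \eqref{apriori} and the inequality $\|w\|_{L^\infty}^{(p+3)/2}\lesssim\|w\|_{L^{p+1}}^{(p+1)/2}\|w\|_{H^1}$ give
\begin{equation}\label{ap2}
\|P_{>L}u\|_{L^2}\lesssim L^{-\sigma},\quad\|P_{>L}u\|_{L^\infty}\lesssim1,\quad H(P_{\le L}u)\lesssim L^{2-2\sigma},\quad\|u\|_{L^\infty}\lesssim\Theta.
\end{equation}
A wave of frequency $L$ goes around the circle in a time $\sim1/L$. Accordingly we set
\[
\|g\|_{[L]}^2=\sup\Big\{L\int_{J'}\!\int_\T|g|^2:\ J'\subset J\text{ an interval},\ |J'|\le1/L\Big\}.
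\]
Then $\|g\|_2\lesssim\|g\|_{[L]}\lesssim\|g\|_{[L']}\le\|g\|_{L^\infty_tL^2_x}$ for $L\lesssim L'$.

\begin{lem}\label{inter}
There is an absolute constant $c>0$ such that, for $L\gtrsim N$,
\begin{gather*}
\|P_Lu\cdot\tau\p_xP_{\le cL}u\|_{[L]}\lesssim L^{1-2\sigma},\\
\|P_Lu\,|\tau u|^{p-1}\|_{[L]}+\|P_LF(u)\|_{[L]}\lesssim\Theta^{\frac{p-3}2}L^{1-2\sigma}\lesssim L^{1-\sigma}.
\end{gather*}
\end{lem}

\begin{proof}
Let $c$ be a small power of $2$ and $c_0=c/128$. Define
\[
Y_L=\sup_\tau\|P_Lu\,|\tau u|^{p-1}\|_{[L]},\qquad Z_L=\sum_{L'>c_0L}Y_{L'},\qquad\zeta_L=L^{\sigma-1}Z_L.
\]
Put $w=P_{\le cL}u$ and $\cC=\cL w-F(w)$. The function $F(P_{\le c_0L}u)$ has frequencies below $cL$. Comparing $F(u)$ and $F(w)$ with it, we find
\begin{equation}\label{src}
\|P_LF(u)\|_{[L]}+\|\cC\|_{[L]}\lesssim Z_L,\qquad\|w_t\|_{[L]}\lesssim L^{2-\sigma}(1+\zeta_L).
\end{equation}
For the second bound we used $\|F(w)\|_{L^2}\lesssim\Theta^{(p-1)/2}L^{1-\sigma}$.

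Split $P_Lu$ smoothly into $O(1/c)$ pieces, each with frequencies within $cL$ of some $\xi_0$, $|\xi_0|\sim L$. Let $h$ be a translate of one piece. Put
\[
j=2\Im(\bar hh_x),\qquad e=\tfrac12|w_x|^2+\tfrac1{p+1}|w|^{p+1},\qquad q=-\Re(\bar w_xw_t).
\]
The local conservation laws are
\[
\p_t|h|^2+\p_xj=2\Im(\bar h\cL h),\qquad\p_te+\p_xq=-\Re(\bar\cC w_t).
\]
Let $\p_x^{-1}$ remove the mean and take the primitive of mean zero. It maps $L^1$ to $L^\infty$. We differentiate $\int_\T|h|^2\p_x^{-1}e$ and integrate over an interval $J'$ of length at most $1/L$. Using \eqref{ap2} and \eqref{src},
\begin{align*}
\Big|\iint(je-|h|^2q)\Big|&\lesssim L^{2-4\sigma}+L^{2-2\sigma}\iint(|j|+|h\cL h|)+L^{-2\sigma}\iint(|q|+|\cC w_t|)\\
&\lesssim L^{2-4\sigma}(1+\zeta_L)^2.
\end{align*}

Let $X=\sup_\tau\iint|\tau h|^2e$. The function $h_x-i\xi_0h$ is $cL$ times an average of translates of $h$. Likewise $w_{xx}$ is $cL$ times an average of translates of $w_x$. Also $|q|\le|w_x|(|w_{xx}|+|w|^p+|\cC|)$, and $|w_x||w|^p\lesssim N^{2/3}e$ by \eqref{thr}. So, with an absolute constant $C$,
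\[
\Big|\iint(je-|h|^2q)-2\xi_0\iint|h|^2e\Big|\le\big(CcL+O(N^{2/3})\big)X+\iint|h|^2|w_x\cC|.
\]
The last integral is $\lesssim L^{2-4\sigma}\zeta_L$, since $\|h\|_\infty^2\lesssim L^{1-2\sigma}$. We take the supremum over the translates $h$. For small $c$ and large $N$ we can absorb the term containing $X$, and we obtain
\begin{equation}\label{he}
\sup_\tau\|P_Lu\cdot\tau e^{1/2}\|_{[L]}\lesssim L^{1-2\sigma}(1+\zeta_L).
\end{equation}

By \eqref{ap2}, $|u|^{p-1}\lesssim1+\Theta^{(p-3)/2}e^{1/2}$. Hence
\begin{equation}\label{YL}
Y_L\lesssim\Theta^{\frac{p-3}2}\big(L^{1-2\sigma}+L^{-\sigma}Z_L\big).
\end{equation}
Since $\sigma>\frac12$, we can sum over dyadic frequencies. With \eqref{thr} this gives $\zeta_L\lesssim N^{-\delta_0}(1+\zeta_{c_0L})$. Trivially $\zeta_L\lesssim\Theta^{p-1}/L\lesssim N^{1/3}$. A bounded number of iterations therefore yields $\zeta_L\lesssim1$. The lemma follows from \eqref{he}, \eqref{YL} and \eqref{src}.
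\end{proof}

\begin{proof}[Proof of Proposition \ref{AC} for $p\ge7$]
Let $L\gtrsim N$. On each time interval of length $1/L$, Lemma \ref{inter} gives $\|h\|_{L^\infty_tL^2_x}+\|\cL h\|_{L^1_tL^2_x}\lesssim L^{-\sigma}$. Apply Duhamel's formula with \eqref{bil} and \eqref{L6} on each such interval, and sum. We get $\|hh'\|_2^2\lesssim L^{-4\sigma}$ for separated factors, and $\|h\|_6^6\lesssim L^{1-6\sigma+\eps}\le L^{-4\sigma}$. Together with the first bound of Lemma \ref{inter}, this shows $\mathcal B_L\lesssim L^{1-2\sigma}$.

The second bound of that lemma and H\"older's inequality give
\[
\mathcal R_L\lesssim\Theta^{p-1}L^{-2\sigma}+\Theta^{p-3}L^{2-4\sigma}\lesssim\Theta^{p-3}L^{2-4\sigma}.
\]
So for $K>N$ the bound in Lemma \ref{NF} is $N^{2\sigma-2\delta_0}K^{2-4\sigma}$. It follows that the last term of $\cE_N$ oscillates by $O(N^{-2\delta_0})$. Next, since $\|P_{>N}u\|_{L^\infty}\lesssim1$,
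\[
H(u)-H(P_{\le N}u)=\pi\sum_{K>N}\sum_kk^2\big(\varphi(k/K)^2-\varphi(2k/K)^2\big)|\hat u(k)|^2+O\big(N^{(2-2\sigma)\frac p{p+1}}\big).
\]
The double sum oscillates by $O(N^{2-2\sigma-2\delta_0})$, again by Lemma \ref{NF}. Since $H(u)$ and the mass are conserved, the proof is complete.
\end{proof}

\section{An inverse Strichartz inequality}\label{Sinv}

From now on $p=5$, and $T$ denotes a negative power of $4$. A \emph{dyadic interval} is a set $[jd,(j+1)d)$ with $j\in\Z$. We measure concentration by
\[
\mathfrak c_T(f)=\sup\big\{|I|^{-1/2}\|S(t)\pi_If\|_{L^\infty}:\ I\text{ dyadic},\ |I|\ge T^{-1/2},\ |t|\le T^{1/2}\big\}\le\|f\|_{L^2}.
\]

\begin{thm}\label{inv}
There is an absolute constant $C$, and for each $A\ge1$ there are $c,T_0>0$, such that the following holds. If $T\le T_0$, $\|f\|_{L^2}\le1$ and $f$ has frequencies $|k|\le T^{-A}$, then
\[
\|S(t)f\|_{L^6([0,T]\times\T)}\le C\,\mathfrak c_T(f)^{1/27}+T^c.
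\]
\end{thm}

By duality and the Christ--Kiselev lemma \cite{CK}, this implies
\begin{equation}\label{lossless}
\|w\|_{L^\infty_tL^2_x}+\|w\|_6\le C\big(\|w(0)\|_{L^2}+\|\cL w\|_{6/5}\big)\quad\text{on }[0,T],
\end{equation}
for functions with frequencies $|k|\le T^{-A}$ and $T\le T_0(A)$. The constant is again absolute.

In this section all frequencies are $O(T^{-A})$. We write $X\lessapprox Y$ if $X\le C_{\eps,A}T^{-\eps}Y$ for every $\eps>0$. Positive exponents $c$ depend only on $A$.

\subsection{Three lemmas}
The first lemma disposes of the times at which the mass is spread out.

\begin{lem}\label{good}
Let $u=S(t)f$, where $\|f\|_{L^2}\le1$ and the frequencies of $f$ lie in an interval of length $d\ge1/T$. Let $T^{1/4}\le\kappa\le1$. Let $G$ be a measurable subset of a time interval of length $T$ such that $\int_{|y-x|\le\kappa}|u(t,y)|^2dy\lesssim\kappa$ for all $t\in G$ and all $x$. Then $\int_G\int_\T|u|^6\lessapprox\kappa^2$.
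\end{lem}

\begin{proof}
By symmetry we may assume that the frequencies lie in $[0,d]$ and that $G\subset[0,T]$. Put $n=T^{-1/2}$, and choose a real $\psi\in C_c^\infty(-1,1)$ with $\sum_l\psi(\xi-l)^2=1$. The functions
\[
\phi_{l,j}(x)=n^{-1/2}\sum_k\psi(k/n-l)e^{ik(x-\pi j/n)},\qquad l\in\Z,\quad0\le j<2n,
\]
form a tight frame of $L^2(\T)$ with an absolute frame constant. Expand $f$ in this frame. Coefficients smaller than $d^{-10}$ are negligible. At the cost of a logarithm, it suffices to bound the part $u_\lambda$ of $u$ coming from the $O(\lambda^{-2})$ coefficients of size $\sim\lambda$.

By Poisson summation, $S(t)\phi_{l,j}$ is the periodization of a Euclidean packet of height $n^{1/2}$. For $|t|\lesssim T$ this packet decays rapidly away from the tube $|x-\pi j/n-2lnt|\le1/n$. Consider the box $[0,T]\times[0,2\pi dT]$, which contains $dT$ periods. Insert a time cutoff and rescale by $(t,x)\mapsto(d^2t,dx)$. We are then in the setting of Theorem \ref{RD} with $R\sim d^2T$. There are $O(dT\lambda^{-2})$ relevant packets. In the original variables, each has $L^6$ norm $O(\lambda)$.

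Let $Y$ be the union of the squares containing a point $(t,x)$ with $t\in G$. At time $t$, a tube meeting such a square is centred within $O(R^\beta T^{1/2})\le T^{1/3}$ of $x$, if $\beta$ is small. So its coefficient $\jb{u(t),S(t)\phi_{l,j}}$ changes negligibly when $u(t)$ is restricted to $|y-x|\le\kappa$. Bessel's inequality for the frame $S(t)\phi_{l,j}$ shows that the square meets $M\lesssim\kappa\lambda^{-2}$ tubes. Hence
\[
dT\int_G\int_\T|u_\lambda|^6\lessapprox(\kappa\lambda^{-2})^2\cdot dT\lambda^{-2}\cdot\lambda^6=dT\kappa^2.\qedhere
\]
\end{proof}

Call $(f_1,f_2)$ a \emph{$d$-pair} if $\|f_i\|_{L^2}\le1$ and the frequencies of $f_1,f_2$ lie in two dyadic intervals of length $d$ at distance at least $d$. We write $u_i=S(t)f_i$. Let $m_Q(f)$ be the maximum of $\|\pi_If\|_{L^2}^2$ over dyadic intervals $I$ of length $Q$.

\begin{lem}\label{key}
Let $(f_1,f_2)$ be a $d$-pair, $1/T\le Q\le d$ and $T\le\theta\le1$. Let $Z$ be a measurable subset of a time interval $J$ of length $1/Q$. Then
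\[
\|u_1u_2\|_{L^\infty(Z\times\T)}\frac{m_Q(f_1)}Q\lesssim\theta\quad\Longrightarrow\quad\int_Z\int_\T|u_1u_2|^3\lessapprox\theta^{1/5}.
\]
\end{lem}

\begin{proof}
Put $\kappa=\theta^{1/5}$. The Fourier coefficients of $|u_1(t)|^2$ are
\[
\rho_h(t)=\sum_k\hat f_1(k+h)\overline{\hat f_1(k)}e^{-i(2kh+h^2)t}.
\]
Call $t$ good if $|\rho_h(t)|\le\kappa$ for $1\le h\le1/\kappa$. At a good time, the Fej\'er mean of $|u_1|^2$ of order $\lfloor1/\kappa\rfloor$ is $O(1)$. So Lemma \ref{good} applies. Using \eqref{L6} for $u_2$, the good times contribute $\lessapprox\kappa$.

By \eqref{mv}, $\int_J|\rho_h|^2\lesssim m_Q(f_1)/Q$. After multiplication by a phase $e^{i\lambda t}$, the time frequencies of $\rho_h$ are $O(d/\kappa)$, and the same bound holds for $\kappa d^{-1}\rho_h'$. Divide $J$ into intervals $J'$ of length $1/d$. Then
\[
\sum_{J'}\sup_{J'}|\rho_h|^2\le d\int_J|\rho_h|^2+2\int_J|\rho_h\rho_h'|\lesssim\frac d\kappa\,\frac{m_Q(f_1)}Q.
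\]
So $O(\kappa^{-4}d\,m_Q(f_1)/Q)$ of the intervals $J'$ contain a time that is not good. On each of them, $\iint|u_1u_2|^2\lesssim1/d$ by \eqref{bil}. These times contribute $\lesssim\kappa^{-4}\theta=\kappa$.
\end{proof}

\begin{lem}\label{win}
Let $\|f\|_{L^2}\le1$ and $\gamma>0$. Divide $[0,1]$ into intervals of length $Q^{-2}$. The number of these intervals which contain a time with
\[
\sum_{I\ \mathrm{dyadic},\ |I|=Q}\|S(t)\pi_If\|_{L^\infty}^2\ge\gamma Q
\]
is $\lessapprox\gamma^{-3}$.
\end{lem}

\begin{proof}
After a Galilean transformation, $v=S(t)\pi_If$ satisfies $\|v\|_{L^\infty}^6\lesssim Q\|v\|_{L^6}^6$ and $\|v_t\|_{L^6}\lesssim Q^2\|v\|_{L^6}$. Summing over the time intervals $J'$ and using \eqref{L6},
\[
\sum_{J'}\sup_{J'}\|v\|_{L^\infty}^6\lesssim Q^3\|v\|_6^6\lessapprox Q^3\|\pi_If\|_{L^2}^6.
\]
By Minkowski's inequality, the sequence $J'\mapsto\sum_I\sup_{J'}\|S(t)\pi_If\|_{L^\infty}^2$ has $\ell^3$ norm $\lessapprox Q$.
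\end{proof}

\subsection{The bilinear inequality}

\begin{prop}\label{bi}
For $T\le T_0(A)$, every $d$-pair satisfies, on $[0,T]\times\T$,
\[
\|u_1u_2\|_3^3\le C\big(d^{-1}\|u_1u_2\|_\infty\big)^{2/3}+T^c,
\]
where $C$ is absolute.
\end{prop}

\begin{proof}
We have $\|u_1u_2\|_\infty\le d$, so the case $d\le1/T$ follows from \eqref{bil}. Let $d>1/T$ and $\theta=T^{1/40}$. Split $f_i$ into the pieces on which $\frac1{2D}<|\hat f_i|^2\le\frac1D$. Let $f_i^\sharp$ be the sum of the $O(\log d)$ pieces with $D\le\theta d$, and $f_i^\flat=f_i-f_i^\sharp$.

\emph{Step 1: $\|u_1^\sharp u_2^\sharp\|_3\lessapprox T^c$.} Take one piece $g_i$ of each $f_i^\sharp$. By symmetry, assume that $g_1$ has the larger parameter $D$. Any Fourier restriction of $g_1$ or $g_2$ has a free evolution bounded by $2D^{1/2}$.

Put $Q_0=1/T$ and $Q_{i+1}=\min(Q_i^2,d)$, and stop at $Q_r=d$. Then $r=O_A(1)$. Define $\theta_r=\theta$ and $\theta_{i-1}=\theta_i^{1/50}$. Say that a frequency is \emph{$i$-sparse} if the dyadic interval $I$ of length $Q_i$ containing it satisfies $\|\pi_Ig_1\|_{L^2}^2\le\theta_iQ_i/D$. Every frequency is $r$-sparse, since $D\le\theta d$. Write $g_1=\sum_{i=0}^rg^{(i)}$ according to the first index $i$ at which a frequency is sparse. Put $v_i=S(t)g^{(i)}$ and $v=S(t)g_2$. By Lemma \ref{key},
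\begin{equation}\label{onewin}
\int_{J'}\int_\T|v_iv|^3\lessapprox\theta_i^{1/5}\qquad\text{for every interval with }|J'|\le1/Q_i.
\end{equation}
This settles $i=0$.

Let $i\ge1$. Since $m_{Q_0}(g^{(i)})\lesssim Q_0/D$, Lemma \ref{key} shows that the times with $\|v_i(t)\|_{L^\infty}\le\theta_{i-1}D^{1/2}$ contribute $\lessapprox\theta_{i-1}^{1/5}$. The frequencies of $g^{(i)}$ are not $(i-1)$-sparse, so they lie in at most $D/(\theta_{i-1}Q_{i-1})$ dyadic intervals $I$ of length $Q_{i-1}$. At the remaining times, Cauchy--Schwarz therefore gives
\[
\sum_I\|\pi_Iv_i(t)\|_{L^\infty}^2\ge\theta_{i-1}^3Q_{i-1}.
\]
By Lemma \ref{win}, these times are covered by $\lessapprox\theta_{i-1}^{-9}$ intervals of length $Q_{i-1}^{-2}\le1/Q_i$. By \eqref{onewin} they contribute $\lessapprox\theta_{i-1}^{-9}\theta_i^{1/5}=\theta_{i-1}$. Each $\theta_i$ is at most $T^c$, so Step 1 is complete.

\emph{Step 2: reduction to few times.} Let $Z$ be the set of $t\in[0,T]$ at which $\|u_1^\flat\|_{L^\infty}$ or $\|u_2^\flat\|_{L^\infty}$ exceeds $\theta^2d^{1/2}$. Write
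\[
u_1u_2=u_1^\flat u_2+u_1^\sharp u_2^\flat+u_1^\sharp u_2^\sharp.
\]
We have $m_{Q_0}(f_i^\flat)/Q_0\lesssim1/(\theta d)$. So Lemma \ref{key} applies to the first two products outside $Z$. With Step 1, the complement of $Z$ contributes $\lessapprox T^c$. By Lemma \ref{win}, $Z$ is covered by $n\lessapprox\theta^{-12}=T^{-3/10}$ intervals of length $d^{-2}$. In particular $nT^{1/3}\le1$ for small $T$.

\emph{Step 3: the set $Z$.} Divide $[0,T]$ into intervals $J_l$ of length $1/d$, and put $Z_l=Z\cap J_l$. Then $\sum_l|Z_l|^{1/3}\le nd^{-2/3}$. We claim that
\begin{equation}\label{orth}
\sum_l\|u_i\|_{L^6(Z_l\times\T)}^2\le C.
\end{equation}
Let $I$ be the frequency interval of $f_i$. By duality we must bound $\|\sum_l\int S(-t)\pi_IG_l\,dt\|_{L^2}^2$ by $C\sum\|G_l\|_{6/5}^2$, for $G_l$ supported in $Z_l\times\T$. By \eqref{vdc} and interpolation, $S(t)\pi_I:L^{6/5}\to L^6$ has norm $\lesssim|t|^{-1/3}$ for $|t|\le2/d$, and $\lesssim d^{2/3}T^{1/3}$ for $1/d\le|t|\le T$. Expand the square. The terms with $|l-l'|\le1$ are handled by the Hardy--Littlewood--Sobolev inequality. The others contribute at most a constant times
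\[
d^{2/3}T^{1/3}\Big(\sum_l|Z_l|^{1/6}\|G_l\|_{6/5}\Big)^2\le nT^{1/3}\sum_l\|G_l\|_{6/5}^2.
\]
This proves \eqref{orth}. Finally, by \eqref{orth} and \eqref{bil},
\[
\int_Z\int_\T|u_1u_2|^3\le\sup_l\|u_1u_2\|_{L^3(J_l\times\T)}^2\sum_l\prod_{i=1}^2\|u_i\|_{L^6(Z_l\times\T)}\le C\big(d^{-1}\|u_1u_2\|_\infty\big)^{2/3}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{inv}}
The summation follows the Euclidean argument of \cite{TVV,BV}. Let $u=S(t)f$, $u_I=\pi_Iu$ and $d_0=T^{-1/2}$. A Whitney decomposition stopped at scale $d_0$ gives $u^2=\sum u_Iu_{I'}$. Here $I,I'$ are dyadic of equal length $d\ge d_0$, at distance at most $30d$, and at distance at least $10d$ unless $d=d_0$. When $d=d_0$, the conclusion of Proposition \ref{bi} needs no separation, because $\|u_1u_2\|_3^3\le T\|u_1u_2\|_\infty^2$.

Take a Schwartz function $\chi$ with $|\chi|\ge1$ on $[0,1]$ and with compactly supported Fourier transform. Put $B_{I,I'}=\|\chi(t/T)u_Iu_{I'}\|_{L^3(\R\times\T)}$. The space-time frequencies $(\xi,\eta)$ of this product satisfy $\xi\in I+I'$ and
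\[
-\eta-\tfrac12\xi^2=\tfrac12(k-k')^2+O(d_0^2),\qquad k\in I,\ k'\in I'.
\]
They lie in parallelograms whose slight dilates have bounded overlap. Interpolation between $L^2$ and $L^\infty$, as in \cite[Lemma 6.1]{TVV}, gives
\[
\|u\|_{L^6([0,T]\times\T)}^3\lesssim\sum B_{I,I'}^{3/2}.
\]

On each time interval of length $T$, the homogeneous form of Proposition \ref{bi} reads
\begin{equation}\label{hom}
\|u_1u_2\|_3\lesssim(\|f_1\|_{L^2}\|f_2\|_{L^2})^{7/9}(d^{-1}\|u_1u_2\|_\infty)^{2/9}+T^c\|f_1\|_{L^2}\|f_2\|_{L^2}.
\end{equation}
For $u_Iu_{I'}$ and times $|t|\le T^{1/2}$, the first term is at most $\mathfrak c_T(f)^{4/9}$.

We need a second bound. Put $q=\frac95$ and $n_I=d^{1/2-1/q}\|\hat f\|_{\ell^q(I)}$. Split $\pi_If$ into the $O(\log d)$ pieces on which $|\hat f|\sim2^jn_Id^{-1/2}$, $j\ge0$, with all smaller coefficients included in $j=0$. The $j$-th piece has $O(2^{-jq}d)$ frequencies. Its $L^2$ norm is $\lesssim2^{j/10}n_I$, and its free evolution is $\lesssim2^{-4j/5}d^{1/2}n_I$. Apply \eqref{hom} to each pair of pieces. Since $\frac79\cdot\frac1{10}-\frac29\cdot\frac45<0$, the first terms sum to $O(n_In_{I'})$.

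The times $|t|>T^{1/2}$ are negligible by the decay of $\chi$. After decreasing $c$, we have shown
\[
B_{I,I'}\lesssim\min\big(\mathfrak c_T(f)^{4/9},n_In_{I'}\big)+T^c\|\pi_If\|_{L^2}\|\pi_{I'}f\|_{L^2}.
\]
Because $q<2<\frac52$, we have $\sum_In_I^{5/2}\lesssim\|f\|_{L^2}^{5/2}$, the sum running over all dyadic intervals. This is \cite[Theorem 1.3]{BV}, applied to the step function $\hat f(\lfloor\xi\rfloor)$. Each $I$ has $O(1)$ partners $I'$, so
\[
\sum B_{I,I'}^{3/2}\lesssim\mathfrak c_T(f)^{1/9}+AT^c\log(1/T).
\]
The theorem follows.\qed

\section{Large mass and almost conservation for the quintic equation}\label{Squintic}

\begin{prop}\label{large}
For every $M$ there is $B$ such that the following holds for $0<\sigma<1$, $A\ge1$ and $T\le T_0(M,\sigma,A)$. If $|J|\le T$ and a smooth solution satisfies $\|u\|_{L^2}^2\le M$ and $\sup_J\|u\|_{H^\sigma}\le T^{-A}$, then $\|u\|_{L^6(J\times\T)}\le B$.
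\end{prop}

We argue with sequences $T_n\to0$ and pass to subsequences freely. A sequence of functions is \emph{localized} if, for some $A$, its $n$-th term has frequencies $|k|\le T_n^{-A}$ for large $n$. Sums and products of localized sequences are localized. The estimate \eqref{lossless} applies to them for large $n$.

\subsection{Euclidean approximation}
Let $d_n\to\infty$ with $d_n\le T_n^{-A}$, and let $|t_n|\le T_n^{1/2}$. The rescaling
\begin{equation}\label{resc}
w\longmapsto d_n^{-1/2}w(t_n+d_n^{-2}t,d_n^{-1}x)
\end{equation}
preserves the equation and the norms in \eqref{lossless}. It maps $[0,T_n]\times\T$ to $J_n\times\T_n$, where $J_n=[a_n,b_n]$ and $\T_n=\R/2\pi d_n\Z$. We identify $\T_n$ with $[-\pi d_n,\pi d_n)$. Assume that $a_n\to a$ and $b_n\to b$ in $[-\infty,\infty]$. For a function $\phi$ on $\R$, let $\phi^{(n)}$ be obtained by restricting $\phi$ to $\T_n$ and applying $P_{\le1/T_n}$.

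\begin{lem}\label{euc}
Let $\phi\in L^2(\R)$ and $G\in L^{6/5}(\R^2)$. On $\R$ and on $\T_n$ respectively, put
\[
U=S(t)\phi-i\int_a^tS(t-t')G\,dt',\qquad U_n=S(t)\phi^{(n)}-i\int_{a_n}^tS(t-t')G^{(n)}dt'.
\]
Then $\|U_n-U\|_{L^6(J_n\times\T_n)}\to0$.
\end{lem}

\begin{proof}
By \eqref{lossless}, the Euclidean Strichartz estimates and density, we may assume that the spatial Fourier transforms of $\phi$ and $G$ lie in $C_c^\infty(\R)$ and $C_c^\infty(\R^2)$. Up to an error $o(1)$ in $L^6$, the function $U_n$ is then the periodization of $U$. This gives convergence on $|t|\le\ell$ for each fixed $\ell$. For $\ell$ large and $\pm t>\ell$, we have $U=S(t)\psi_\pm$ with $\hat\psi_\pm\in C_c^\infty$. It remains to show that the periodization of such a wave is small on $J_n\cap\{|t|>\ell\}$.

In the original variables this periodization is $d_n^{-1/2}$ times an average of translates of the kernel $\mathcal K$ in \eqref{weyl}, with $d\sim d_n$. Its $L^2$ norm is bounded. So the sixth power of its $L^6$ norm is at most a constant times
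\[
d^{-2}\int_{\ell d_n^{-2}\le|t|\le2T_n^{1/2}}\|\mathcal K(t)\|_{L^\infty}^4dt\lesssim\frac1\ell+\sum_{q\le d}\frac{qT_n^{1/2}}{q^2}\lesssim\frac1\ell+T_n^{1/2}\log d.
\]
Here we covered the range of $t$ by Dirichlet's theorem and applied \eqref{weyl}. The fraction $0$ gives the first term, and there are $O(qT_n^{1/2})$ relevant nonzero fractions with denominator $q$. Now let $n\to\infty$ and then $\ell\to\infty$.
\end{proof}

\begin{lem}\label{cpt}
Let $w_n$ be a localized sequence on $J_n\times\T_n$, with $\|w_n(a_n)\|_{L^2}+\|\cL w_n\|_{6/5}$ bounded. Then $w_n$, extended by zero, is precompact in $L^r_{\rm loc}(\R^2)$ for $r<6$.
\end{lem}

\begin{proof}
By \eqref{lossless}, $w_n$ is bounded in $L^6$ and in $L^\infty_tL^2_x$, so it suffices to treat $r=2$. The numbers $\xi^2$, with $\xi\in d_n^{-1}\Z$ and $\xi\ge K$, are $K/d_n$-separated. We apply \eqref{mv} for each fixed $x$, to positive and negative frequencies in turn, and find
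\[
\|P_{>K}S(t)g\|_{L^2([-\ell,\ell]^2)}^2\lesssim_\ell(K^{-1}+d_n^{-1})\|g\|_{L^2(\T_n)}^2.
\]
By \eqref{lossless} and the Christ--Kiselev lemma, the square of the $L^2([-\ell,\ell]^2)$ norm of $P_{>K}w_n$ is also $O_\ell(K^{-1}+d_n^{-1})$. For fixed $K$, the functions $P_{\le K}w_n$ are bounded and equicontinuous on $J_n\times\T_n$, by Bernstein's inequality and the bound on $\cL w_n$.
\end{proof}

\subsection{Induction on the mass}

\begin{lem}\label{ind}
For every $M$ there is $B$ with the following property. Let $f_n$ be localized, with $\limsup\|f_n\|_{L^2}^2\le M$, and let $\delta>0$. Along a subsequence there are localized $w_n$ on $[0,T_n]\times\T$ such that
\[
w_n(0)=f_n,\qquad\limsup\|w_n\|_6\le B,\qquad\limsup\|\cL w_n-F(w_n)\|_{6/5}\le\delta.
\]
\end{lem}

\begin{proof}
We find $c,C>0$, depending only on $M$, with the following property for every $m\le M$: if the statement holds for mass $m-c$ with bound $B'$, then it holds for mass $m$ with bound $B'+C$. The statement is vacuous for negative mass, so finitely many steps prove the lemma.

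Let $\eta$ be a small absolute constant. If $\limsup\|S(t)f_n\|_6\le\eta$, then by \eqref{lossless} a Picard iterate of high enough order has the required properties, with bound $2\eta$.

Otherwise, Theorem \ref{inv} gives dyadic intervals $I_n$ of length $d_n\ge T_n^{-1/2}$, times $|t_n|\le T_n^{1/2}$ and points $x_n$ such that
\[
d_n^{-1/2}|S(t_n)\pi_{I_n}f_n(x_n)|\gtrsim_M1.
\]
This forces $d_n$ and the endpoints of $I_n$ to be bounded by a power of $1/T_n$. By a Galilean transformation and a translation, we may assume $I_n=[0,d_n)$ and $x_n=0$. We pass to the variables \eqref{resc}, and write the free solution there as $S(t)g_n$.

Let $\phi$ be a weak limit of $g_n$ in $L^2(\R)$. The rescaled kernel of $\pi_{I_n}$ is $O(\jb x^{-1})$ on $\T_n$ and converges pointwise, hence in $L^2(\R)$. Therefore $\|\phi\|_{L^2}^2\ge c=c(M)$. The remainder $r_n=g_n-\phi^{(n)}$ is localized, tends weakly to $0$, and has $\limsup\|r_n\|_{L^2}^2\le m-c$. The induction hypothesis provides $w_n$ with $w_n(a_n)=S(a_n)r_n$, with bound $B'$ and with any prescribed error $\delta'$.

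Extend $w_n$ and $\cL w_n$ by zero. By Lemma \ref{cpt} we may assume that $w_n\to w$ in $L^5_{\rm loc}$, and that $\cL w_n\rightharpoonup G$ in $L^{6/5}(\R^2)$. Then $\|w\|_6\le B'$ and $\|G-F(w)\|_{6/5}\le\delta'$. For $\hat\psi\in C_c^\infty$, $t\in(a,b)$ and large $n$,
\[
\jb{w_n(t),S(t)\psi^{(n)}}=\jb{r_n,\psi^{(n)}}-i\int_{a_n}^t\jb{\cL w_n,S(t')\psi^{(n)}}\,dt'.
\]
Lemma \ref{euc} lets us pass to the limit, and we get $w=-i\int_a^tS(t-t')G\,dt'$ on $(a,b)$. Divide $(a,b)$ into $O_{B'}(1)$ intervals on which $\|w\|_6$ is small, and apply the Euclidean Strichartz estimate on each in turn. This gives
\[
\|w\|_6\le C(B')\delta'.
\]
If $(a,b)$ is empty, then $w=0$.

Let $U$ be given by Theorem \ref{dod} for $\phi$ and $a$. Let $U_n$ be given by Lemma \ref{euc} with forcing $F(U)$. Then $w_n+U_n$ is localized, has the correct initial value, and satisfies $\limsup\|w_n+U_n\|_6\le B'+C(M)$. Moreover $\|\cL U_n-F(U_n)\|_{6/5}\to0$. Approximating $U$ in $L^6$ by bounded functions of compact support, we see that
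\[
\limsup\|w_nU_n\|_3\le\|wU\|_3\le C(B',M)\delta'.
\]
Finally, $|F(w_n+U_n)-F(w_n)-F(U_n)|\lesssim|w_nU_n|(|w_n|+|U_n|)^3$. So the error of $w_n+U_n$ is at most $C(B',M)\delta'$, which is less than $\delta$ for small $\delta'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{large}]
Let $B$ be as in Lemma \ref{ind}. We show that $B+1$ is a valid bound. If not, there are $T_n\to0$ and solutions $u_n$ satisfying the hypotheses on intervals $[0,T_n']\subset[0,T_n]$, with $\|u_n\|_6=B+1$. By \eqref{crude}, for large $A'$ the projector $P=P_{\le T_n^{-A'}}$ satisfies
\[
\|u_n-Pu_n\|_6\to0,\qquad\|PF(u_n)-F(Pu_n)\|_{6/5}\to0.
\]
Apply Lemma \ref{ind} to $f_n=Pu_n(0)$. Divide $[0,T_n']$ into $O_B(1)$ intervals on which $u_n$ and $w_n$ have small $L^6$ norm. Applying \eqref{lossless} to $Pu_n-w_n$ on each in turn gives $\limsup\|u_n-w_n\|_6\le C(B)\delta$. For small $\delta$ this is a contradiction.
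\end{proof}

\subsection{Proof of Proposition \ref{AC} for $p=5$}
We first show that, for small $\eps>0$,
\begin{equation}\label{env}
\|u\|_6\lesssim_\eps N^\eps,\qquad\|P_Lu\|_6\lesssim_\eps(LN)^\eps\lambda_L\qquad\text{on }J\times\T.
\end{equation}
Take $T\sim N^{-\eps}$. By Proposition \ref{large} and \eqref{apriori}, $J$ splits into $O(N^\eps)$ intervals of length at most $T$ on which $\|u\|_6\le\eta$, for any fixed $\eta>0$. On one of them, put $Y=\sup_LL^{-\eps}\lambda_L^{-1}\|P_Lu\|_6$. If $A'$ is large, the frequencies $L>N^{A'}$ contribute $O(1)$ to $Y$, by \eqref{crude}. For $L\le N^{A'}$, \eqref{lossless} gives
\[
\|P_Lu\|_6\le C_R\lambda_L+C\eta^4\sum_{L'\ge L/100}\|P_{L'}u\|_6\le C_R\lambda_L+C_\sigma\eta^4L^\eps\lambda_LY.
\]
Hence $Y\lesssim1$ for small $\eta$, and \eqref{env} follows.

Fix $K\ge N$. In the rest of this proof, $\lessapprox$ allows factors $K^\eps$. Put $\ell=K^{1-\sigma/2}$, $u_*=P_{\le\ell}u$ and $y=P_{>K/128}u$. By \eqref{env}, $\|u-u_*\|_6\lessapprox K^{-\sigma/2}$ and $\|y\|_6\lessapprox K^{-\sigma}$. With $V=3|u_*|^4$ and $W=2|u_*|^2u_*^2$, Taylor's formula gives
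\begin{equation}\label{para}
\|F(u)-F(u-y)-Vy-W\bar y\|_{6/5}\lessapprox K^{-3\sigma/2}.
\end{equation}
The term $F(u-y)$ has frequencies below $K/10$. For $P=P_K$ or $P=P_{\le K}$,
\begin{equation}\label{comm}
\|[P,V]y\|_{6/5}+\|[P,W]\bar y\|_{6/5}\lesssim K^{-1}\|(V_x,W_x)\|_{3/2}\|y\|_6\lessapprox K^{-3\sigma/2}.
\end{equation}

\emph{Low frequencies.} Let $K=N$ and $w=P_{\le N}u$. The estimate \eqref{para} also holds with $w$ and $P_{\le N}y$ in place of $u$ and $y$, and with the same $V,W$. By \eqref{comm}, the function $\cC=\cL w-F(w)$ satisfies $\|\cC\|_{6/5}\lessapprox N^{-3\sigma/2}$. Put $g=-w_{xx}+F(w)$. Then $iw_t=g+\cC$, so $|\frac d{dt}H(w)|\le\int|g\cC|$. By \eqref{env} and the bound $\|w\|_\infty^2\lesssim N^{1-\sigma}$, we have $\|g\|_6\lessapprox N^{2-\sigma}$. Therefore
\[
\osc_JH(P_{\le N}u)\lessapprox N^{2-5\sigma/2}.
\]

\emph{High frequencies.} Let $K>N$ and $h=P_Ku$. By \eqref{para} and \eqref{comm}, $\cL h=Vh+W\bar h$ up to an error $\lessapprox K^{-3\sigma/2}$ in $L^{6/5}$. Since $V$ is real,
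\[
\osc_J\|h\|_{L^2}^2\lessapprox K^{-5\sigma/2}+\sup_{J'\subset J}\Big|\int_{J'}\!\int_\T\bar Wh^2\Big|,
\]
where $J'$ ranges over intervals. Put $v=\p_x^{-1}h$, so that $2h^2=\cL(v^2)-2v\cL v$. Integration by parts bounds the last term by a constant times
\[
\|W\|_\infty\big(\|v\|_{L^\infty_tL^2_x}^2+\|v\|_6\|\cL v\|_{6/5}\big)+\iint|\cL W||v|^2.
\]
The three norms of $v$ and $\cL v$ appearing here are $\lessapprox K^{-1-\sigma}$. By Bernstein's inequality, $\|v\|_\infty\lesssim K^{-1/2-\sigma}$ and $\|u_*\|_\infty\lesssim\ell^{1/2}$. The equation for $u_*$ gives $\cL W=W_1+W_2$, where $\|W_1\|_{3/2}\lessapprox\ell^2$ accounts for the terms with two derivatives, and $\|W_2\|_{6/5}\lessapprox\ell^{3/2}$ for those containing $P_{\le\ell}F(u)$. The total is
\[
\lessapprox\big((\ell/K)^2+(\ell/K)^{3/2}\big)K^{-2\sigma}\lesssim K^{-5\sigma/2}.
\]
Summing over $K$ proves the proposition with $\delta=\sigma/4$.\qed

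\section{Probabilistic smoothing and control of the truncated densities}\label{Sprob}

It remains to prove Proposition \ref{Qprob}. Fix $\sigma>0$ with $s-\frac35<\sigma<s-\frac12$, and let $J$ be as in Section \ref{Sqi}. Put $u=\pi_N\Phi^N_tu_0^\omega$ and $z=\pi_NS(t)u_0^\omega$. Following the scheme of \cite{B96}, we remove a phase and subtract the linear solution:
\[
\exp\Big(\frac{3i}{2\pi}\int_0^t\|u(t')\|_{L^4}^4dt'\Big)u=z+v.
\]
The function $z+v$ solves the truncated equation with the symbol
\[
c_{\rm g}(\vec k)=1-\#\{j\in\{1,3,5\}:k_j=k_6\}
\]
inserted in the nonlinearity, where $k_6$ is the output frequency.

In this section, implicit constants in pathwise estimates may be random, but they are bounded in probability uniformly in $N$. By Theorem \ref{T1} and the convergence of $\Phi^N$, we have $\sup_N\sup_J\|u\|_{H^\sigma}<\infty$ almost surely. By \eqref{crude}, $u$, $z$ and $v$ are then $O(1)$ in $X^{\sigma,b}(J)$ for some $b>\frac12$. We use extensions to $t\in\R$ without comment. Taking moduli of Fourier transforms and using \eqref{L6X}, we get, for entries with frequencies $O(L)$,
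\begin{equation}\label{six}
\Big|\int\Lambda(c;u_1,\dots,u_6)\,dt\Big|\lesssim L^\eps\|c\|_{\ell^\infty}\prod_j\|u_j\|_{X^{0,b'}}.
\end{equation}
Multiplication by $1_J$ is bounded on $X^{0,b'}$, since $b'<\frac12$.

\subsection{A multilinear Gaussian estimate}
Let $\|v\|_{W^\delta}$ be the $\ell^1L^1$ norm of the space-time Fourier transform of $v$, with weight $\jb k^\delta$. For $b>\frac12$,
\begin{equation}\label{wiener}
\|P_Lv\|_{W^\delta}\lesssim L^{\frac12+\delta-r}\|v\|_{X^{r,b}}.
\end{equation}
For each $K$, let $M=M(K)\in[1,K]$ and let $c_K$ be a deterministic symbol with $|c_K|\lesssim1$. We assume that on the support of $c_K$:
\begin{enumerate}
\item[(i)] some value $k$ with $|k|\ge K/2$ occurs among the $k_j$, and the set of slots where it occurs is not a single matched pair;
\item[(ii)] at least three slots satisfy $\jb{k_j}\ge M$.
\end{enumerate}
We also consider the following condition, which is stronger than (i):
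\begin{enumerate}
\item[(i$'$)] some value $k$ with $|k|\ge K/2$ satisfies $\sum_{j:k_j=k}\iota_j\ne0$.
\end{enumerate}

\begin{lem}\label{rand}
Let $\eps>0$ and $0\le\delta\le s-\frac12$. There is $b'<\frac12$ such that the following bounds hold simultaneously for all $K$, all $w$ supported in $J\times\T$, and all $v_j$ with frequencies $|k|\le K/50$.

\emph{(a)} If one slot carries $w$ and each other slot $j$ carries $z$ or $v_j$, then
\[
\Big|\int_J\Lambda(c_K;\cdots)\,dt\Big|\lesssim K^{-s+\eps}M^{-\delta}\|w\|_{X^{0,b'}}\prod\|v_j\|_{W^\delta}.
\]

\emph{(b)} If \emph{(i$'$)} holds and each slot $j$ carries $z$ or $v_j$, then
\[
\Big|\int_J\Lambda(c_K;\cdots)\,dt\Big|\lesssim K^{-2s+\eps}M^{-\delta}\prod\|v_j\|_{W^\delta}.
\]
\end{lem}

\begin{proof}
We use the following count. If all frequencies but two are fixed, and these two slots are not matched, then at most two points of $\Gamma$ satisfy $\Omega=m$.

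(a) Fix the frequencies $\vec k_V$ of the $v$-slots and put $\gamma=M^{-\delta}\prod_{j\in V}\jb{k_j}^\delta$. Let $G_{k,m}$ be the sum of $c_K\prod\jb{k_j}^{-s}g_{k_j}^{\iota_j}$ over the frequencies $|k_j|\le N$ of the $z$-slots, subject to $\vec k\in\Gamma$, to $\Omega=m$, and to the $w$-slot having frequency $k$. Put $S_m=\sum_k|G_{k,m}|^2$. Lemma \ref{pair} gives $\sum_m\E S_m\lesssim1$. We claim that
\begin{equation}\label{var}
\E S_m\lesssim K^{-2s}\gamma^2.
\end{equation}

Fix a pairing of the $z$-slots and consider the value given by (i). If two different free variables take this value, the sum of the weights in Lemma \ref{pair} is $O(K^{1-4s})$, which is acceptable. Otherwise there is an unpaired $z$-slot $j$ with $|k_j|\gtrsim K$ that is not matched with the $w$-slot. Indeed, if an unpaired $z$-slot takes the value, it has this property by (i). If none does, then (i) forces the $w$-slot to take it. In that case the relation defining $\Gamma$ supplies $j$, since paired frequencies cancel and the $v$-slots contribute at most $K/10$.

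Slot $j$ has weight $O(K^{-2s})$. Once the other free variables are fixed, there are at most two choices for $(k_j,k)$. By (ii), some slot other than $j$ and the $w$-slot has $\jb{k_l}\ge M$. If it is a $v$-slot, then $\gamma\ge1$. If it is a $z$-slot, summing its weight gives $O(M^{1-2s})=O(\gamma^2)$. This proves \eqref{var}.

The Wiener chaos estimate now gives $\E\sum_mS_m^q\lesssim_q(K^{-2s}\gamma^2)^{q-1}$. There are $O(K^5)$ choices of $\vec k_V$. So for $q$ large in terms of $\eps$,
\[
\sup_N\E\sum_K\sum_{\vec k_V}\big(K^{2s-2\eps}\gamma^{-2}\|S\|_{\ell^q}\big)^q<\infty.
\]
Thus $\|S\|_{\ell^q}^{1/2}\lesssim K^{-s+\eps}\gamma$ simultaneously for all $K$ and $\vec k_V$.

Write each $v_j$ as a superposition of plane waves. For fixed plane waves, the integral is the pairing of $G_{k,m}$ with the space-time Fourier transform of $S(-t)w$, sampled at the time frequencies $\pm(m-\eta_0)$ for some real $\eta_0$. Since $w$ has compact support in time, the weighted $\ell^2$ norm of these samples is controlled by $\|w\|_{X^{0,b'}}$. So the integral is at most a constant times
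\[
\Big(\sum_m\jb{m-\eta_0}^{-2b'}S_m\Big)^{1/2}\|w\|_{X^{0,b'}}\lesssim\|S\|_{\ell^q}^{1/2}\|w\|_{X^{0,b'}},
\]
provided $2b'>1-1/q$. Integrating over the plane waves proves (a).

(b) Define $G_m$ in the same way, without a $w$-slot. For any pairing, (i$'$) gives an unpaired $z$-slot with frequency at least $K/2$ in modulus. The relation defining $\Gamma$ gives a second one with frequency $\gtrsim K$. These two are not matched, so the count above yields $\E|G_m|^2\lesssim K^{-4s}\gamma^2$. For fixed plane waves, the integral is $\lesssim\sum_m\jb{m-\eta_0}^{-1}|G_m|\lesssim\|G\|_{\ell^{2q}}$. We conclude as in (a).
\end{proof}

\subsection{Smoothing}

\begin{lem}\label{smooth}
For every $r<s$ there is $b>\frac12$ such that $\|v\|_{X^{r,b}(J)}\lesssim1$.
\end{lem}

\begin{proof}
The claim holds for $r=\sigma$. Assuming it for some $r\ge\sigma$, we prove it for all exponents below $\min(s,r+\sigma/20)$. Finitely many such steps prove the lemma. Since $v(0)=0$, the linear estimate and duality reduce the step to the bound
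\[
\Big|\int\Lambda(c_{\rm g};z+v,\dots,z+v,P_Kw)\,dt\Big|\lesssim K^{-\min(s,r+\sigma/20)+C\eps}
\]
for large $K$. Here $w$ is supported in $J\times\T$ and $\|w\|_{X^{0,b'}}\le1$, with $b'<\frac12$ close to $\frac12$ in terms of $\eps$. The new value of $b$ is $1-b'$. Expand the form and decompose each factor $v$ dyadically. Let $\Pi$ be the product of the dyadic sizes of these factors.

If $\Pi<K/100$, apply Lemma \ref{rand}(a) with $M=1$, $\delta=0$ and $c_K=c_{\rm g}1_{|k_6|\ge K/2}$. Condition (i) holds for the value $k_6$. By \eqref{wiener}, each term is $\lesssim K^{-s+\eps}\Pi^{1/2-r}$. The sum is $\lesssim K^{-\min(s,r+s-1/2)+C\eps}$, which suffices.

If $\Pi\ge K/100$, decompose the factors $z$ as well, and let $\Pi'$ be the product of their sizes. By \eqref{six}, each term is $\lesssim\Pi^{\eps-r}(\Pi')^{\eps-\sigma}$. So the terms with $\Pi\ge K^{21/20}$ or $\Pi'\ge K^{1/10}$ sum to $O(K^{-r-\sigma/20+C\eps})$.

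In the remaining terms, one factor $v$ has frequency $\sim K$ and the other four inputs have frequencies $O(K^{1/10})$. If $c_{\rm g}\ne0$, this factor is not matched with slot $6$, so $|\Omega|\gtrsim K$. Hence one of the six modulations is $\gtrsim K$. Put the factor with that modulation in $L^2_t$. In the space variable, put the two high factors in $L^2$ and the four low ones in $L^\infty$. This bounds the term by $K^{-r-b'+1/5}\le K^{-r-1/4}$. There are $O((\log K)^5)$ such terms.
\end{proof}

\subsection{Proof of Proposition \ref{Qprob}}
Let $a_K$ be the dyadic pieces of $\jb k^{2s}$. By \eqref{flux}, it suffices to show that $|\int_J\Lambda(\psi_{a_K})\,dt|\lesssim K^{-c}$ for large $K$ and some $c>0$. Bounded values of $K$ are controlled by the mass. Put $M=K^{1/10}$ and write $\psi_{a_K}=\psi'+\psi''$, where $\psi''$ is the restriction to the region in which (ii) holds.

On the support of $\psi'$, two frequencies have size $\sim K$ and are not matched, and the other four are at most $M$. If the two high slots have equal signs, then $|\Omega|\sim K^2$. If they have opposite signs and their frequencies differ by $h\ne0$, then $|\Omega|\sim K|h|$ and $|\psi'|\lesssim K^{2s-1}|h|$. In both cases $|\psi'/\Omega|\lesssim K^{2s-2}$.

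We apply \eqref{nf}, and estimate the Fourier coefficients of the high factors in $\ell^2$ and those of the low factors in $\ell^1$. By \eqref{crude} and Bernstein's inequality, $\cL u$ has $L^1_t\ell^2$ norm $\lesssim K^{1/3-\sigma+\eps}$ on frequencies $\sim K$, and $L^1_t\ell^1$ norm $\lesssim M$ on frequencies $\le M$. Hence
\[
\Big|\int_J\Lambda(\psi')\,dt\Big|\lesssim K^{2s-2-2\sigma+\eps}\big(K^{1/3}M^2+M^{5/2}\big)\lesssim K^{-1/5}.
\]

The form $\Lambda(\psi'')$ is unchanged when $u$ is replaced by $z+v$. The symbol $K^{-2s}\psi''$ satisfies (i$'$) and (ii). Fix $\delta=\frac12(s-\frac12)$ and apply Lemma \ref{smooth} with $r$ close to $s$. By \eqref{wiener}, $\|v\|_{W^\delta}\lesssim1$. Write $v=P_{\le K/128}v+v^{\rm hi}$, so that $\|v^{\rm hi}\|_{X^{0,b}}\lesssim K^{-r}$, and expand the form.
\begin{itemize}
\item Terms without $v^{\rm hi}$ are $\lesssim K^\eps M^{-\delta}$, by Lemma \ref{rand}(b).
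\item Terms with exactly one $v^{\rm hi}$ are $\lesssim K^{s-r+\eps}M^{-\delta}$, by Lemma \ref{rand}(a) with $w=1_Jv^{\rm hi}$.
\item In terms with at least two factors $v^{\rm hi}$, condition (ii) provides a further factor with frequency $\gtrsim M$. Dyadic decomposition and \eqref{six} give the bound $K^{2(s-r)+C\eps}M^{-\sigma}$.
\end{itemize}
All three bounds are negative powers of $K$ once $s-r$ and $\eps$ are small. This proves Proposition \ref{Qprob} and completes the proof of Theorem \ref{T2}.\qed

\end{document}
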